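\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\def \N {\mathbb N}
\def \E {\mathbb E}
\def \G {\mathbb G}
\def \A {\mathcal A}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{section}

\begin{document}

\title{Pointwise ergodic theorems for amenable discrete quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Lindenstrauss' maximal inequality and pointwise ergodic theorem to unimodular discrete quantum groups. The results hold in $L^1$, along every tempered F\o lner sequence, and for every trace preserving action on a finite von Neumann algebra.
\end{abstract}

\maketitle

\section{Introduction}

Birkhoff's theorem was carried from a single transformation to several commuting ones by Wiener, and then to groups with F\o lner sets of bounded doubling by Tempelman \cite{Te}. Many amenable groups have no such sets. Shulman \cite{Sh} found the weaker condition now called temperedness and proved convergence in $L^2$ under it. In 2001 Lindenstrauss \cite{L} obtained the full theorem. For countable groups it reads as follows.

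\begin{thm} \label{classical}
Let a countable group act by measure preserving transformations of a probability space $(Y,\nu)$. Let $\{F_n: n\in\N\}$ be a F\o lner sequence with $|\bigcup_{k<n}F_k^{-1}F_n|\le C|F_n|$ for all $n$. Then, for each $f\in L^1(Y,\nu)$, the averages
$$\frac{1}{|F_n|}\sum_{g\in F_n}f(gy)$$
converge for $\nu$-a.e. $y\in Y$.
\end{thm}

Every F\o lner sequence has a subsequence with this property, so the theorem applies to all countable amenable groups.

Discrete quantum groups include the discrete groups, the duals of compact groups, and many objects which are neither. They act on von Neumann algebras, where the substitute for almost everywhere convergence is the almost uniform convergence used by Lance \cite{La} and Yeadon \cite{Ye}. All the ingredients of Theorem \ref{classical} make sense for them. Group elements become irreducible representations of the compact dual, products become tensor products, and a representation of dimension $d$ is counted $d^2$ times. Amenability is then equivalent to the existence of F\o lner sets \cite{HI, Ky, To}.

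The \emph{mean} ergodic theorem is known in this setting, by work of Runde and Viselter \cite{RV} and of Huang \cite{Hu}. The problem which we consider is whether the \emph{pointwise} theorem holds as well.

We show that it does. Let a unimodular discrete quantum group act on a finite von Neumann algebra, preserving a trace. Then the averages along any tempered sequence satisfy the maximal inequality of weak type $(1,1)$ (Theorem \ref{maximal}). If the sequence is also F\o lner, they converge bilaterally almost uniformly for every element of $L^1$, and almost uniformly for every element of $L^2$ (Theorem \ref{pointwise}). No hypothesis on growth or on the fusion rules is made. Unimodularity is the natural assumption when there is an invariant trace (Remark \ref{kac}). We do not treat infinite traces or non-tracial invariant states.

The closest earlier pointwise results concern ordinary groups acting on von Neumann algebras. Junge and Xu \cite{JX} proved the maximal inequalities in $L^p$ for a single operator. Hong, Liao and Wang \cite{HLW} treated groups satisfying doubling conditions. Cadilhac and Wang \cite{CW} constructed, in each amenable group, a particular F\o lner sequence which is good in $L^1$. Another approach dominates a sparse subsequence of the averages by the Ces\`aro means of one Markov operator \cite{Ch}. We know of no earlier pointwise theorem along F\o lner sets for general amenable quantum groups, even along a specially chosen sequence.

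Lindenstrauss' proof runs through the scales from the largest to the smallest. At each scale it keeps a random set of points, of density about $1/|F_n|$, and discards a neighbourhood of them. We keep this outline, in the form given to it by Naor and Tao \cite{NT}, and use spectral projections for the exceptional sets as Cuculescu did for martingales \cite{Cu}. The difficulty is that a quantum group has no points to choose. Our substitute is a \emph{free} sample. We enlarge the algebra, together with the action, by a free circular system. Inside any projection $b$ we then find a projection of trace at most $\tau(b)/|F_n|$ whose $F_n$-neighbourhood dominates, after conditioning on the original algebra, half of the $F_n$-average of $b$ (Proposition \ref{sample}). Actions of quantum groups on free Gaussian algebras and on free products go back to Shlyakhtenko and Ueda \cite{SU} and Vaes \cite{Va}. It is their use in a covering argument which is new here.

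Section \ref{preli} fixes notation for quantum groups and their actions. Section \ref{prepa} estimates supports and constructs the enlarged action, and Section \ref{free} produces the free sample. The two main theorems are proved in Section \ref{main}. Some special cases are written out in Section \ref{appli}.

\section{Preliminaries} \label{preli}

We describe a discrete quantum group $\Gamma$ through its compact dual $\G$. The facts in the next two paragraphs may be found in \cite{NeT, Wo}.

Let $\A$ be the Hopf $*$-algebra of matrix coefficients of $\G$ and $h$ its Haar state, which is faithful on $\A$. A \emph{representation} is a unitary matrix $U\in M_d(\A)$ with $\Delta(U_{ij})=\sum_k U_{ik}\otimes U_{kj}$. An \emph{intertwiner} from $U$ to $V$ is a scalar matrix $T$ with $TU=VT$; its adjoint is then an intertwiner from $V$ to $U$. The tensor product has entries $(U\otimes V)_{(i,k),(j,l)}=U_{ij}V_{kl}$. Let $I$ be the set of classes of irreducible representations, which we suppose countable. For $a\in I$ fix a representative $u^a$, of dimension $d_a$.

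We always assume that $\Gamma$ is \emph{unimodular}, that is, $\G$ is of Kac type. Then $\bar U=(U_{ij}^*)$ is unitary for every representation $U$, so that
\begin{equation} \label{unitary}
\sum_i U_{ij}^*U_{il}=\delta_{jl},\qquad \sum_j U_{ij}U_{kj}^*=\delta_{ik},\qquad \sum_j U_{kj}^*U_{ij}=\delta_{ik}.
\end{equation}
The elements $\sqrt{d_a}\,u^a_{ij}$ form a basis of $\A$ which is orthonormal for $\langle u,v\rangle=h(u^*v)$. Write $\bar a$ for the class of $\overline{u^a}$, and $N_{ab}^c$ for the multiplicity of $c$ in $a\otimes b$. One has
\begin{equation} \label{frobenius}
N_{ab}^c=N_{\bar a c}^b,\qquad \sum_c N_{ab}^c d_c=d_ad_b.
\end{equation}

For finite sets $F,F'\subseteq I$ put
$$|F|=\sum_{a\in F}d_a^2,\qquad \bar F=\{\bar a: a\in F\},$$
$$FF'=\{c\in I: N_{ab}^c>0\text{ for some }a\in F,\ b\in F'\}.$$
Let $\{F_n: n\in\N\}$ be a sequence of non-empty finite subsets of $I$. It is a \emph{F\o lner sequence} if $|\{b\}F_n\setminus F_n|/|F_n|\to0$ for each $b\in I$. It is \emph{tempered with constant $C$} if
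$$\Big|\bigcup_{k<n}\bar F_kF_n\Big|\le C|F_n|\quad\text{for all }n.$$

By Tomatsu \cite{To}, $\Gamma$ is amenable if and only if $\G$ is coamenable. By Kyed \cite{Ky}, $\G$ is coamenable if and only if its fusion algebra satisfies the F\o lner condition of Hiai and Izumi \cite{HI}. In particular, an amenable $\Gamma$ has a F\o lner sequence. (The left and right versions of the condition are exchanged by $F\mapsto\bar F$.)

\begin{lem} \label{subsequence}
Every F\o lner sequence has a subsequence which is tempered with constant $2$.
\end{lem}
\begin{proof}
Given $n_1<\dots<n_{j-1}$, let $K=\bigcup_{i<j}\bar F_{n_i}$. Since $K$ is finite, we can choose $n_j>n_{j-1}$ with $|KF_{n_j}\setminus F_{n_j}|\le|F_{n_j}|$.
\end{proof}

Let $M$ be a von Neumann algebra with a faithful normal tracial state $\tau$. A \emph{trace preserving action} of $\Gamma$ assigns to each representation $U$, of dimension $d$, a unital normal $*$-homomorphism
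$$\alpha_U: M\to M_d(M),\qquad \alpha_U(x)=(\alpha^U_{ij}(x)),$$
subject to the following rules.
\begin{enumerate}
\item[(A1)] The trivial representation acts as the identity, and $\alpha^{U\otimes V}_{(i,k),(j,l)}=\alpha^U_{ij}\circ\alpha^V_{kl}$.
\item[(A2)] $T\alpha_U(x)=\alpha_V(x)T$ for every intertwiner $T$ from $U$ to $V$.
\item[(A3)] $\tau(\alpha^U_{ij}(x))=\delta_{ij}\tau(x)$.
\end{enumerate}
This is the usual definition written in components. Indeed, $\ell^\infty(\Gamma)=\prod_a M_{d_a}(\mathbb C)$, and (A1), (A2) say that $\alpha=(\alpha_{u^a})_{a\in I}: M\to M\,\bar\otimes\,\ell^\infty(\Gamma)$ satisfies $(\alpha\otimes\id)\alpha=(\id\otimes\widehat\Delta)\alpha$ and $(\id\otimes\widehat\varepsilon)\alpha=\id$. We abbreviate $\alpha_{u^a}$ to $\alpha_a$, and call $(M,\tau,\alpha)$ a \emph{$\Gamma$-system}.

An \emph{extension} of this system is a $\Gamma$-system whose algebra contains $M$ as a unital von Neumann subalgebra, and whose trace and action restrict to those of $M$. We use the same letters for the extended trace and action, and write $E_M$ for the trace preserving conditional expectation onto $M$.

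Let $M^\alpha=\{x\in M: \alpha_a(x)=x\otimes1\text{ for all }a\}$, and let $\E$ be the trace preserving conditional expectation onto this subalgebra. Define
\begin{equation} \label{averages}
P_a=\frac1{d_a}\sum_i\alpha^a_{ii},\qquad A_F=\frac1{|F|}\sum_{a\in F}d_a^2P_{\bar a},\qquad A_F^*=\frac1{|F|}\sum_{a\in F}d_a^2P_a.
\end{equation}
These maps are unital, completely positive and trace preserving. They therefore extend to positive contractions of every $L^p(M)$.

If $\Gamma$ is an ordinary group, then $I=\Gamma$, all $d_a$ equal $1$, and $\bar g=g^{-1}$. For $M=L^\infty(Y,\nu)$ and $\alpha_gf=f\circ g^{-1}$, the operators $A_{F_n}$ are the averages of Theorem \ref{classical}.

\begin{lem} \label{rules}
For $a,b\in I$ and $x,y\in M$,
$$P_aP_b=\sum_c\frac{N_{ab}^cd_c}{d_ad_b}P_c,\qquad \tau(P_a(x)y)=\tau(xP_{\bar a}(y)).$$
In particular, $\tau(A_F(x)y)=\tau(xA_F^*(y))$.
\end{lem}
\begin{proof}
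By (A2), the map $\sum_i\alpha^U_{ii}$ depends only on the class of $U$ and is additive under direct sums. By (A1), it is multiplicative under tensor products. This gives the first formula.

Let $U=u^a$. By \eqref{unitary}, the vector $\sum_je_j\otimes e_j$ is an intertwiner from the trivial representation to $U\otimes\bar U$. Hence $\sum_j\alpha^U_{mj}(\alpha^{\bar U}_{ij}(y))=\delta_{mi}y$. Using (A3) and then the multiplicativity of $\alpha_U$, we obtain
\begin{align*}
\tau(x\,\alpha^{\bar U}_{ii}(y))&=\sum_j\tau\big(\alpha^U_{ij}(x\,\alpha^{\bar U}_{ij}(y))\big)\\
&=\sum_{j,m}\tau\big(\alpha^U_{im}(x)\,\alpha^U_{mj}(\alpha^{\bar U}_{ij}(y))\big)=\tau(\alpha^U_{ii}(x)y).
\end{align*}
Now sum over $i$.
\end{proof}

A sequence $x_n$ in $L^1(M)$ converges to $x$ \emph{bilaterally almost uniformly} if, for each $\epsilon>0$, there is a projection $e\in M$ with $\tau(1-e)\le\epsilon$ and $\|e(x_n-x)e\|_\infty\to0$. It converges \emph{almost uniformly} if one can require $\|(x_n-x)e\|_\infty\to0$. When $M$ is commutative, both notions coincide with almost everywhere convergence, by Egorov's theorem.

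\begin{rem} \label{kac}
Suppose that an arbitrary discrete quantum group acts with an invariant faithful trace. Let $\A$ act on $M$ by $u^a_{ij}\cdot x=\alpha^a_{ij}(x)$. Invariance gives $\tau((u\cdot x)y)=\tau(x\,(S(u)\cdot y))$, where $S$ is the antipode. Applying this twice and using the trace property, one finds that $u$ and $S^2(u)$ act in the same way. So the action factors through the quotient of $\A$ by the relations $u=S^2(u)$, which is of Kac type. We shall not use this remark.
\end{rem}

\section{Preparations} \label{prepa}

Write $\supp x$ for the support projection of a positive element $x$. The first lemma says that, as far as supports are concerned, $P_a$ behaves like an average of $d_a^2$ translations.

\begin{lem} \label{support}
For every projection $p\in M$ and every $a\in I$,
$$\tau(\supp P_a(p))\le d_a^2\,\tau(p).$$
\end{lem}
\begin{proof}
The projection $Q=\alpha_a(p)$ has $(\tau\otimes\Tr)(Q)=d_a\tau(p)$ by (A3). Let $e_{ii}$ be a diagonal matrix unit. The support of $e_{ii}Qe_{ii}$ is the left support of $e_{ii}Q$, which is equivalent to a subprojection of $Q$. Hence $\tau(\supp Q_{ii})\le d_a\tau(p)$. The support of $P_a(p)$ is the supremum of these $d_a$ projections.
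\end{proof}

We next recall a formula from free probability \cite{NS, VDN}. Take a free family of standard circular elements indexed by the orthonormal basis $\{\sqrt{d_a}\,u^a_{ij}\}$, and let $L$ be the tracial von Neumann algebra which they generate. Extending by linearity gives a map $s:\A\to L$ with
\begin{equation} \label{covariance}
\begin{gathered}
\tau(s(u)^*s(v))=\tau(s(v)s(u)^*)=h(u^*v),\\
\tau(s(u)s(v))=\tau(s(u)^*s(v)^*)=0.
\end{gathered}
\end{equation}
Let $\widetilde M=M*L$ be the tracial free product. Call the elements $s(u)$ and $s(u)^*$ \emph{letters}. For letters $x_1,\dots,x_k$ and $m_0,\dots,m_k\in M$, the free Wick formula states that
\begin{equation} \label{wick}
E_M(m_0x_1m_1\cdots x_km_k)=\sum_\pi W_\pi.
\end{equation}
Here $\pi$ runs over the non-crossing pairings of $\{1,\dots,k\}$. The element $W_\pi\in M$ is computed by repeating the following step until no letter is left: choose two letters $x,x'$ which are paired by $\pi$ and consecutive among those remaining, and replace the subword $xmx'$, where $m\in M$, by the scalar $\tau(xx')\tau(m)$.

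The next proposition combines two known kinds of action, on free Gaussian algebras and on free products (compare \cite{SU, Va}). We prove the form that we need.

\begin{prop} \label{extension}
Every $\Gamma$-system $(M,\tau,\alpha)$ has an extension to $\widetilde M=M*L$ such that
$$\alpha^U_{ij}(s(u))=s(U_{ij}u)$$
for every representation $U$ and every $u\in\A$.
\end{prop}
\begin{proof}
Fix $U$, of dimension $d$. To the letter $x=s(u)$ associate the matrix $x^U=(s(U_{ij}u))_{ij}$, and to $x^*$ associate its adjoint. We claim that any two letters satisfy
\begin{equation} \label{pair}
(\tau\otimes\id)(x^Ux'^U)=\tau(xx')\,1.
\end{equation}
Both sides vanish if neither letter is starred or if both are. For $x=s(u)^*$ and $x'=s(v)$, the $(j,l)$ entry on the left is
$$\sum_ih(u^*U_{ij}^*U_{il}v)=\delta_{jl}\,h(u^*v).$$
For $x=s(u)$ and $x'=s(v)^*$, the $(i,k)$ entry is
$$\sum_jh(v^*U_{kj}^*U_{ij}u)=\delta_{ik}\,h(v^*u).$$
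We have used \eqref{covariance} and \eqref{unitary}. This proves \eqref{pair}.

For a word $w=m_0x_1m_1\cdots x_km_k$, put
$$w^U=\alpha_U(m_0)\,x_1^U\,\alpha_U(m_1)\cdots x_k^U\,\alpha_U(m_k).$$
Apply \eqref{wick} to each entry of $w^U$, and fix a pairing $\pi$. By linearity, one step in the computation of $W_\pi$ replaces a factor $x^U\alpha_U(m)x'^U$ by the scalar matrix with entries
$$\sum_{j,k}\tau(x^U_{ij}x'^U_{kl})\,\tau(\alpha^U_{jk}(m))=\tau(xx')\,\tau(m)\,\delta_{il};$$
the equality follows from (A3) and \eqref{pair}. This is the same scalar as in the corresponding step for $w$. The two neighbouring factors $\alpha_U(m')$ and $\alpha_U(m'')$ then combine to $\alpha_U(m'm'')$, and we may continue. Thus $(E_M\otimes\id)(w^U)=\alpha_U(E_M(w))$, and so
\begin{equation} \label{moments}
(\tau\otimes\id)(w^U)=\tau(w)\,1.
\end{equation}

The assignment $w\mapsto w^U$ respects products and adjoints of formal words. By \eqref{moments}, a linear combination of words has the same $L^2$-norm in $\widetilde M$ as its image has in $M_d(\widetilde M)$, with the normalized trace. The assignment therefore defines a trace preserving $*$-homomorphism on the $*$-algebra generated by $M$ and the letters. Such a homomorphism extends to a normal one on the generated von Neumann algebra. Call the extension $\alpha_U$. It satisfies (A3), by \eqref{moments} and normality.

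The identities in (A1) compare two normal $*$-homomorphisms. They hold on $M$, and they hold on each $s(u)$ because
$$\alpha^U_{ij}(\alpha^V_{kl}(s(u)))=s(U_{ij}V_{kl}u).$$
So they hold everywhere. Finally, the elements $x$ which satisfy (A2) for all intertwiners form a weakly closed algebra. It is closed under adjoints, since the class of intertwiners is. It contains $M$, and it contains $s(u)$ because $s$ is linear. Hence it is $\widetilde M$.
\end{proof}

\section{A free sample of a projection} \label{free}

Suppose for a moment that $B$ is a subset of an ordinary group, and keep each of its points independently with probability $1/|F|$. If $B'$ is the resulting set, then a point $g$ lies in $FB'$ with probability at least $\frac12|F^{-1}g\cap B|/|F|$. The following proposition is the quantum form of this observation.

\begin{prop} \label{sample}
Let $(M,\tau,\alpha)$ be a $\Gamma$-system, $b\in M$ a projection and $F\subseteq I$ a non-empty finite set. Then some extension of the system contains a projection $p\le b$ such that
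$$\tau(p)\le\frac{\tau(b)}{|F|}\qquad\text{and}\qquad E_M\big(\supp A_F^*(p)\big)\ge\frac12A_F^*(b).$$
\end{prop}
\begin{proof}
We may assume that $\beta=\tau(b)>0$. Put $\rho=\beta/|F|$ and $g=A_F^*(b)$, so that $0\le g\le1$.

The algebra $L$ contains a semicircular element, and hence projections of every trace in $[0,1]$. After one application of Proposition \ref{extension}, we may therefore suppose that $M$ contains a projection $r$ with $\tau(r)=\rho$. This replacement is harmless, because $g$ lies in the original algebra and conditional expectations compose.

Apply Proposition \ref{extension} again, and set
$$c=s(1),\qquad y=\frac1\beta\,bcrc^*b,\qquad p=\supp y,\qquad Y=|F|\,A_F^*(y).$$
The projection $p$ is the left support of $bcr$. Thus $p\le b$ and $\tau(p)\le\tau(r)=\rho$.

\medskip
\noindent {\bf Step One: the first moment of $Y$.}
\medskip

Write $b^a_{ik}=\alpha^a_{ik}(b)$, $r^a_{ik}=\alpha^a_{ik}(r)$ and $s^a_{kl}=s(\sqrt{d_a}\,u^a_{kl})$. The $s^a_{kl}$ are the standard circular generators of $L$, and $\alpha^a_{kl}(c)=d_a^{-1/2}s^a_{kl}$. Since $\alpha_a$ is a $*$-homomorphism, \eqref{averages} gives
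\begin{equation} \label{expansion}
Y=\frac1\beta\sum_{a\in F}\ \sum_{i,k,l,k',l'}b^a_{ik}\,s^a_{kl}\,r^a_{ll'}\,(s^a_{k'l'})^*\,b^a_{k'i}.
\end{equation}
The matrices $(b^a_{ik})$ and $(r^a_{ik})$ are projections. By \eqref{wick} and (A3),
\begin{equation} \label{first}
E_M(Y)=\frac1\beta\sum_{a\in F}\sum_{i,k,l}\tau(r^a_{ll})\,b^a_{ik}b^a_{ki}=\frac\rho\beta\sum_{a\in F}d_a\sum_ib^a_{ii}=g.
\end{equation}

\medskip
\noindent {\bf Step Two: the second moment of $Y$.}
\medskip

By \eqref{expansion}, $\beta^2Y^2$ is the sum of the words
$$b^a_{ik}\,s^a_{kl}\,r^a_{ll'}\,(s^a_{k'l'})^*\,b^a_{k'i}\;b^{a'}_{jm}\,s^{a'}_{mn}\,r^{a'}_{nn'}\,(s^{a'}_{m'n'})^*\,b^{a'}_{m'j}.$$
There are two non-crossing pairings of four letters. The pairing $\{1,2\},\{3,4\}$ contributes $E_M(Y)^2=g^2$ to $E_M(Y^2)$. The pairing $\{1,4\},\{2,3\}$ requires $a'=a$, $(m,n)=(k',l')$ and $(m',n')=(k,l)$. Its contribution is
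\begin{equation} \label{nested}
\frac1{\beta^2}\sum_{a\in F}\sum_{i,j}\Big(\sum_{k'}\tau(b^a_{k'i}b^a_{jk'})\Big)\Big(\sum_{l,l'}\tau(r^a_{ll'}r^a_{l'l})\Big)\sum_kb^a_{ik}b^a_{kj}.
\end{equation}
Since $\tau$ is a trace, the first bracket equals $\tau(b^a_{ji})=\delta_{ij}\beta$. The second equals $\sum_l\tau(r^a_{ll})=d_a\rho$. The last sum is $b^a_{ij}$. Hence \eqref{nested} equals
$$\frac\rho\beta\sum_{a\in F}d_a\sum_ib^a_{ii}=g,$$
and therefore
\begin{equation} \label{second}
E_M(Y^2)=g^2+g\le2g.
\end{equation}

\medskip
\noindent {\bf Step Three: the support.}
\medskip

The function $t-t^2/4$ is at most $1$ and vanishes at $0$. Thus $\supp Y\ge Y-Y^2/4$. Also $y\le\|y\|p$, so that $\supp Y\le\supp A_F^*(p)$. By \eqref{first} and \eqref{second},
$$E_M\big(\supp A_F^*(p)\big)\ge g-\frac{2g}4=\frac g2.\qedhere$$
\end{proof}

\section{The main results} \label{main}

In this section $(M,\tau,\alpha)$ is a $\Gamma$-system, $\{F_n: n\in\N\}$ is tempered with constant $C$, and $A_n=A_{F_n}$. The first theorem does not require amenability.

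\begin{thm} \label{maximal}
For every positive $f\in L^1(M)$ and every $\lambda>0$, there is a projection $e\in M$ such that
$$eA_n(f)e\le\lambda e\ \text{ for all }n\in\N,\qquad \tau(1-e)\le\frac{8(C+1)}\lambda\|f\|_1.$$
\end{thm}

\begin{thm} \label{pointwise}
Assume in addition that $\{F_n: n\in\N\}$ is a F\o lner sequence. Then:
\begin{enumerate}
\item for $1\le p<\infty$ and $x\in L^p(M)$, one has $A_n(x)\to\E(x)$ in $L^p(M)$;
\item for $x\in L^1(M)$, one has $A_n(x)\to\E(x)$ bilaterally almost uniformly;
\item for $x\in L^2(M)$, one has $A_n(x)\to\E(x)$ almost uniformly.
\end{enumerate}
\end{thm}

We begin with the covering argument, for finitely many scales and a bounded element.

\begin{lem} \label{covering}
Let $f\in M$ be positive, $\lambda>0$ and $N\in\N$. There is $v\in M$ with $0\le v\le1$ such that
$$vA_n(f)v\le\lambda v\ \text{ for }1\le n\le N,\qquad \tau(1-v)\le\frac{2(C+1)}\lambda\tau(f).$$
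\end{lem}
\begin{proof}
Put $K_n=\bigcup_{k<n}\bar F_kF_n$. We construct successive extensions
$$M=M_N\subseteq M_{N-1}\subseteq\dots\subseteq M_0$$
and projections $q_n\in M_n$, starting from $q_N=1$.

Suppose that $M_n$ and $q_n$ have been constructed for some $n\ge1$. Let
$$b_n=1_{(\lambda,\infty)}\big(q_nA_n(f)q_n\big)\in M_n.$$
Then $b_n\le q_n$, and
\begin{equation} \label{cut}
\lambda\tau(b_n)\le\tau(b_nA_n(f)),\qquad (q_n-b_n)A_n(f)(q_n-b_n)\le\lambda(q_n-b_n).
\end{equation}
Apply Proposition \ref{sample} to $M_n$, $b_n$ and $F_n$. It gives an extension $M_{n-1}$ and a projection $p_n\le b_n$ in it. Writing $z_n=\supp A_n^*(p_n)$, we have
\begin{equation} \label{chosen}
\tau(p_n)\le\frac{\tau(b_n)}{|F_n|},\qquad E_{M_n}(z_n)\ge\frac12A_n^*(b_n).
\end{equation}
Now define
$$w_n=\bigvee_{c\in K_n}\supp P_c(p_n),\qquad q_{n-1}=q_n\wedge(1-w_n).$$
This completes the construction. By Lemma \ref{support}, temperedness and \eqref{chosen},
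\begin{equation} \label{discarded}
\tau(w_n)\le|K_n|\,\tau(p_n)\le C\tau(b_n).
\end{equation}

We claim that $z_1,\dots,z_N$ are pairwise orthogonal. Let $k<n$. By Lemma \ref{rules}, $A_kA_n^*$ is a convex combination of maps $P_c$ with $c\in\bar F_kF_n\subseteq K_n$. So the support of $A_kA_n^*(p_n)$ is dominated by $w_n$. On the other hand, $p_k\le q_k\le1-w_n$. Hence
$$\tau\big(A_k^*(p_k)\,A_n^*(p_n)\big)=\tau\big(p_k\,A_kA_n^*(p_n)\big)=0.$$
Two positive elements whose product has trace zero have orthogonal supports. This proves the claim.

Since $f\in M_n$ is positive, \eqref{cut} and \eqref{chosen} give
$$\lambda\tau(b_n)\le\tau(fA_n^*(b_n))\le2\tau(fE_{M_n}(z_n))=2\tau(fz_n).$$
By the claim $\sum_nz_n\le1$, and so
\begin{equation} \label{total}
\sum_{n=1}^N\tau(b_n)\le\frac2\lambda\tau(f).
\end{equation}

Let
$$q=\bigwedge_{n=1}^N\big((1-w_n)\wedge(1-b_n)\big)\in M_0.$$
By \eqref{discarded} and \eqref{total}, $\tau(1-q)\le2(C+1)\tau(f)/\lambda$. Moreover $q\le q_n-b_n$ for each $n$, so $qA_n(f)q\le\lambda q$ by \eqref{cut}.

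It remains to return to $M$. Put $v=E_M(q)$, so that $\tau(1-v)=\tau(1-q)$. Apply the Schwarz inequality $E_M(x)^*E_M(x)\le E_M(x^*x)$ to $x=A_n(f)^{1/2}q$. Since $A_n(f)\in M$, we get
$$vA_n(f)v\le E_M(qA_n(f)q)\le\lambda v.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{maximal}]
Let $f_N=\min(f,N)$, defined by functional calculus. Apply Lemma \ref{covering} to $f_N$, $\lambda/2$ and $N$, and call the resulting element $v_N$. As $f_j\le f_N$ for $j\le N$,
$$v_NA_n(f_j)v_N\le\frac\lambda2v_N\quad(n,j\le N),\qquad \tau(1-v_N)\le\frac{4(C+1)}\lambda\|f\|_1.$$
Let $v$ be a weak$^*$ cluster point of the sequence $v_N$. Then $0\le v\le1$, and $v$ satisfies the same trace bound. For each $\xi\in L^2(M)$, weak lower semicontinuity of the norm gives
$$\|A_n(f_j)^{1/2}v\xi\|^2\le\frac\lambda2\langle\xi,v\xi\rangle.$$
Thus $vA_n(f_j)v\le\frac\lambda2v$ for all $n$ and $j$.

Put $e=1_{[1/2,1]}(v)$. Since $1-e\le2(1-v)$, this projection satisfies the required trace bound. Let $v'$ be the inverse of $ve$ in $eMe$, so that $v'\le2e$ and $vv'=v'v=e$. Then
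$$eA_n(f_j)e=v'\,vA_n(f_j)v\,v'\le\frac\lambda2v'\le\lambda e.$$
Finally $A_n(f_j)\to A_n(f)$ in $L^1(M)$ as $j\to\infty$, and the positive cone is closed.
\end{proof}

To deduce convergence we need a dense set of elements for which it is uniform.

\begin{lem} \label{coboundary}
For $x\in M$, $b\in I$ and a non-empty finite set $F\subseteq I$,
$$\|A_F(x-P_{\bar b}x)\|_\infty\le\frac{2\,|\{b\}F\setminus F|}{|F|}\|x\|_\infty.$$
\end{lem}
\begin{proof}
Let $\mu(c)=d_c^2/|F|$ for $c\in F$ and $\mu(c)=0$ otherwise, so that $A_F=\sum_c\mu(c)P_{\bar c}$. By Lemma \ref{rules}, $P_bA_F^*=\sum_c\mu'(c)P_c$, where
$$\mu'(c)=\frac{d_c}{|F|\,d_b}\sum_{a\in F}N_{ba}^cd_a.$$
Taking adjoints gives $A_FP_{\bar b}=\sum_c\mu'(c)P_{\bar c}$. By \eqref{frobenius}, $\mu'$ is a probability measure with $\mu'(c)\le d_c^2/|F|$, and it is carried by $\{b\}F$. Thus $\mu'\le\mu$ on $F$, and
$$\|\mu'-\mu\|_1=2\mu'(I\setminus F)\le\frac{2\,|\{b\}F\setminus F|}{|F|}.$$
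The lemma follows because each $P_{\bar c}$ is a contraction of $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pointwise}]
Part (1) is the mean ergodic theorem of \cite{Hu, RV}. We include its short proof, since it also supplies the dense set.

Let $D_0$ be the linear span of the elements $x-P_ax$, with $x\in M$ and $a\in I$. By Lemma \ref{rules}, the orthogonal complement of $D_0$ in $L^2(M)$ is the space $H$ of vectors fixed by every $P_a$. Each $A_n$ is the identity on $H$. By Lemma \ref{coboundary}, $\|A_n(y)\|_\infty\to0$ for $y\in D_0$. Hence $A_n$ converges strongly on $L^2(M)$ to the orthogonal projection $\Pi$ onto $H$.

If $x\in M$, then $\|A_n(x)\|_\infty\le\|x\|_\infty$, and so $x'=\Pi x$ belongs to $M$. For the normalized trace on $M_{d_a}(M)$,
$$\|\alpha_a(x')-x'\otimes1\|_2^2=2\|x'\|_2^2-2\operatorname{Re}\tau(x'^*P_a(x'))=0.$$
Thus $\Pi(M)\subseteq M^\alpha\subseteq H$. It follows that $H$ is the closure of $M^\alpha$ and that $\Pi=\E$. For $x\in M$, bounded convergence in $L^2$ implies convergence in each $L^p$ with $p<\infty$. Since $M$ is dense in $L^p(M)$, (1) follows.

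We have also shown that $D=M^\alpha+D_0$ is dense in $L^2(M)$, and hence in $L^1(M)$, and that
\begin{equation} \label{uniform}
\|A_n(y)-\E(y)\|_\infty\to0\quad\text{for }y\in D.
\end{equation}

Put $\kappa=8(C+1)+1$. For positive $f\in L^1(M)$ and $\lambda>0$, intersect the projection of Theorem \ref{maximal} with $1_{[0,\lambda]}(\E(f))$. This gives a projection $e$ such that
\begin{equation} \label{both}
\tau(1-e)\le\frac\kappa\lambda\|f\|_1,\qquad e\E(f)e\le\lambda e,\qquad eA_n(f)e\le\lambda e\ \text{ for all }n.
\end{equation}

To prove (2), let $x\in L^1(M)$ and $\epsilon>0$. Choose $y_j\in D$ with $\|x-y_j\|_1\le\epsilon4^{-j}/(4\kappa)$. Write $x-y_j=f_1-f_2+i(f_3-f_4)$, where the $f_k$ are positive and $\|f_k\|_1\le\|x-y_j\|_1$. Apply \eqref{both} to each $f_k$ with $\lambda=2^{-j}$, and let $e_j$ be the infimum of the four projections. Then $\tau(1-e_j)\le\epsilon2^{-j}$ and
$$\sup_n\|e_j(A_n-\E)(x-y_j)e_j\|_\infty\le8\cdot2^{-j}.$$
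The projection $e=\bigwedge_{j\ge1}e_j$ has $\tau(1-e)\le\epsilon$. By \eqref{uniform},
$$\limsup_{n\to\infty}\|e(A_n(x)-\E(x))e\|_\infty\le8\cdot2^{-j}$$
for every $j$. This proves (2).

To prove (3), let $x\in L^2(M)$ and $\epsilon>0$. Choose $y_j\in D$ so that $t_j=x-y_j$ satisfies $\|t_j\|_2^2\le\epsilon4^{-j}/\kappa$. Let $e_j$ be given by \eqref{both} for $f=t_j^*t_j$ and $\lambda=2^{-j}$. The Schwarz inequality $A_n(t)^*A_n(t)\le A_n(t^*t)$ holds for $t\in M$, and extends to $t\in L^2(M)$ by continuity. The same is true of $\E$. Hence
$$\sup_n\|(A_n-\E)(t_j)e_j\|_\infty\le2\cdot2^{-j/2}.$$
We conclude as before, with $e=\bigwedge_{j\ge1}e_j$.
\end{proof}

Lemma \ref{subsequence} now gives the following statement for all amenable unimodular quantum groups.

\begin{cor} \label{all}
Let $\Gamma$ be an amenable unimodular discrete quantum group. Every F\o lner sequence of $\Gamma$ has a subsequence along which the conclusions of Theorems \ref{maximal} and \ref{pointwise} hold, with $C=2$, for all $\Gamma$-systems.
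\end{cor}

The interpolation theorem of Junge and Xu \cite[Theorem 3.1]{JX} has the following special case. Suppose that a sequence of positive maps is uniformly bounded on $M$ and is of weak type $(1,1)$ in the sense of Theorem \ref{maximal}. Then for $1<p<\infty$ the images of a positive element of $L^p(M)$ have a common majorant in $L^p(M)$, with a norm bound depending only on $p$ and the two given constants. We therefore also have the strong maximal inequality.

\begin{cor} \label{strong}
Let $\{F_n: n\in\N\}$ be tempered with constant $C$, and let $1<p<\infty$. There is a constant $C_p$, depending only on $p$ and $C$, with the following property. For each positive $f\in L^p(M)$ there is $g\in L^p(M)$ with $\|g\|_p\le C_p\|f\|_p$ and $A_n(f)\le g$ for all $n$.
\end{cor}

\section{Applications of the main results} \label{appli}

\subsection{The case of polynomial growth}\

Let $S\subseteq I$ be a finite set which contains the trivial class and satisfies $\bar S=S$ and $\bigcup_nS^n=I$. Suppose that $|S^n|/n^\delta$ has a finite positive limit for some $\delta\ge0$. Put $F_n=S^n$. Then $\bar F_kF_n\subseteq S^{2n}$ for $k<n$, and $\{b\}F_n\subseteq S^{n+m}$ for $b\in S^m$. So the sequence of balls is a tempered F\o lner sequence, and no passage to a subsequence is needed.

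For example, the irreducible representations of $SU(2)$ are labelled by the integers $k\ge0$, with $d_k=k+1$. The free orthogonal quantum group $O_2^+$ is of Kac type and has the same fusion rules and dimensions \cite{Ba}. In both cases $S=\{0,1\}$ gives $S^n=\{0,\dots,n\}$ and $|S^n|\sim n^3/3$. Thus, for every trace preserving action of the dual of either quantum group and every $x\in L^1(M)$,
$$\frac6{(n+1)(n+2)(2n+3)}\sum_{k=0}^n(k+1)^2P_k(x)\longrightarrow\E(x)$$
bilaterally almost uniformly.

\subsection{The case of the dual of a compact group}\

Every compact metrizable group $G$ is of Kac type and coamenable. Trace preserving actions of its dual are the coactions of $G$ which preserve a trace. Corollary \ref{all} therefore gives a pointwise ergodic theorem for these coactions, with no assumption that $G$ is connected or a Lie group.

\subsection{The case of inner actions}\

Let $\pi:\A\to M$ be a unital $*$-homomorphism, and put
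$$\alpha_U(x)=\pi(U)(x\otimes1)\pi(U)^*,\qquad\text{so that}\qquad \alpha^U_{ij}(x)=\sum_k\pi(U_{ik})\,x\,\pi(U_{jk})^*.$$
Conditions (A1) and (A2) follow directly from the definition. Condition (A3) follows from the trace property and the last identity in \eqref{unitary}. The fixed point algebra is the relative commutant $\pi(\A)'\cap M$. Theorem \ref{pointwise} takes the following form.

\begin{cor}
Let $\{F_n: n\in\N\}$ be a tempered F\o lner sequence of $\Gamma$. For every $x\in L^1(M)$, the elements
$$\frac1{|F_n|}\sum_{a\in F_n}d_a\sum_{i,j}\pi(u^a_{ij})^*\,x\,\pi(u^a_{ij})$$
converge bilaterally almost uniformly to the conditional expectation of $x$ onto $\pi(\A)'\cap M$.
\end{cor}

In particular, take $M=L^\infty(\G)$ with its Haar trace, and let $\pi$ be the inclusion. Then these averages converge bilaterally almost uniformly to the centre-valued trace of $x$.

\end{document}
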